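\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{MainTheorem}{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathcal I}
\newcommand{\rk}{\mathfrak r}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PSp}{\operatorname{PSp}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}

\begin{document}

\title[Finite quotients of mapping class groups]{Rank, modular representations, and finite quotients of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be the mapping class group of a closed surface of genus $g\geq 13$. We prove that the Torelli group has nilpotent image in every finite quotient of $\Ga$ of order less than $2^{4^{g-3}}$, and non-solvable image in some quotient of order at most $2^{g^24^{g+1}}$. We also show that the finite simple classical groups of dimension less than $2^{g-2}$ which are quotients of $\Ga$ are exactly the groups $\PSp_{2g}(p)$. This answers a question of Zimmermann in an exponential range of dimensions. Both results rest on a classification of the irreducible projective representations of $\Ga$ of dimension less than $2^{g-2}$ in positive characteristic, where the previous bound was $2g$. To obtain it, we attach to a representation a rank, defined by commuting Dehn twists. We show that the dimension is at least exponential in the rank, and that irreducible representations of rank at most $g-2$ come from $\Sp_{2g}(p)$.
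\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In this paper, we study finite quotients of mapping class groups. We determine, up to a factor $O(g^2)$ in the exponent, the least order of a quotient in which the Torelli group has non-nilpotent image.

Let $\Ga$ be the mapping class group of a compact oriented surface of genus $g\geq 3$ with at most one boundary component. The action on homology gives a surjection $\Ga\to\Sp_{2g}(\Z)$, whose kernel is the {\em Torelli group} $\I$. In particular, $\PSp_{2g}(p)$ is a quotient of $\Ga$ for every prime $p$. Zimmermann \cite{Z} asked which finite simple groups are quotients of $\Ga$, and conjectured that the smallest one is $\Sp_{2g}(2)$. Kielak and Pierro \cite{KP} proved this conjecture, after showing that projective representations of $\Ga$ of dimension less than $2g$ are trivial over every field. On the other hand, quantum representations yield many classical simple quotients, of dimension at least exponential in $g$, see \cite{MR,Fu,DGS}.

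To decide what happens between these two ranges, one needs representations of $\Ga$ in positive characteristic. Over $\C$ much is known, see \cite{FH,Ko,KSZZ,Br}, and most recently \cite{DR}, where rigidity is obtained by relating complex representations to algebraic representations of $\Sp_{2g}(\C)$. However, the non-trivial complex representations of a classical group of dimension $n$ have degree exponential in $n$, see \cite[\S5.3]{KL}. So even an exponential bound over $\C$ can exclude only those classical groups with $n=O(g)$. In positive characteristic, the bound $2g$ of \cite{KP} is the best we are aware of.

Let $\F$ be an algebraically closed field, and let $V$ be a non-zero finite-dimensional $\F\Ga$-module. Write $T_c$ for the Dehn twist about a curve $c$. We define the {\em rank} $\rk(V)$ as the largest $r$ for which there are disjoint curves $c_1,\dots,c_r$ with connected complement such that
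$$(T_{c_1}-1)\cdots(T_{c_r}-1)V\neq 0.$$
Thus $0\leq\rk(V)\leq g$. For symmetric groups in characteristic $\neq2$, the same definition with disjoint transpositions gives the $2$-rank of Kleshchev, Larsen and Tiep \cite{KLT}, who use it to bound dimensions from below.

Our first result (see Theorem~\ref{TSmall}) describes the irreducible modules of all but the two largest ranks:

\begin{MainTheorem}\label{TA}
Let $\F$ have characteristic $p>0$. Then every irreducible $\F\Ga$-module of rank at most $g-2$ is inflated from $\Sp_{2g}(p)$.
\end{MainTheorem}

The proof attaches to $V$ a $V$-valued function of several curves which is additive in each of them. We show that such a function with the least possible number of variables takes values fixed by $\I$. For one variable, additive functions were described by Humphries and Johnson \cite{HJ}, and families of vectors depending on several variables also appear in \cite{DR}. Our arguments with these functions are integral, so they work in every characteristic. We claim nothing new over $\C$.

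Modules of large rank have large dimension, and this leads to a classification (see Theorems~\ref{TDim} and \ref{TClass}):

\begin{MainTheorem}\label{TB}
Let $\F$ have characteristic $p>0$.
\begin{enumerate}
\item[{\rm (i)}] Every non-zero $\F\Ga$-module $V$ satisfies $\dim V\geq 2^{\min\{\rk(V),\,g-2\}}$.
\item[{\rm (ii)}] Every irreducible projective representation of $\Ga$ over $\F$ of dimension less than $2^{g-2}$ is afforded by an irreducible $\F\Sp_{2g}(p)$-module.
\end{enumerate}
\end{MainTheorem}

By Steinberg's theorem, the modules in (ii) are the irreducible modules of the algebraic group $\Sp_{2g}(\F)$ with $p$-restricted highest weight and dimension less than $2^{g-2}$. An exponential bound is necessary, because of the Weil modules of $\Sp_{2g}(3)$ and $\Sp_{2g}(5)$.

Our main applications concern finite quotients, and they use the classification of finite simple groups. The first one (see Theorem~\ref{TSimple}) answers Zimmermann's question for all groups of Lie type other than the classical groups of exponentially large dimension. We do not determine which of the latter occur.

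\begin{MainTheorem}\label{TC}
Let $g\geq10$. Then every finite simple quotient of $\Ga$ is one of the following:
\begin{enumerate}
\item[{\rm (i)}] $\PSp_{2g}(p)$ for a prime $p$;
\item[{\rm (ii)}] an alternating group of degree at least $2^{g-1}(2^g-1)$;
\item[{\rm (iii)}] a classical group whose natural module has dimension at least $2^{g-2}$.
\end{enumerate}
\end{MainTheorem}

The bound in (ii) is due to Berrick, Gebhardt and Paris \cite{BGP}. The second application (see Theorems~\ref{TLower} and \ref{TUpper}) treats arbitrary finite quotients:

\begin{MainTheorem}\label{TD}
Let $g\geq 13$.
\begin{enumerate}
\item[{\rm (i)}] The image of $\I$ is nilpotent in every finite quotient of $\Ga$ of order less than $2^{4^{g-3}}$.
\item[{\rm (ii)}] The image of $\I$ is non-solvable in some finite quotient of $\Ga$ of order at most $2^{g^24^{g+1}}$.
\end{enumerate}
\end{MainTheorem}

Thus the least order $m(g)$ of a quotient in which $\I$ has non-nilpotent image satisfies
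$$\log_2\log_2 m(g)=2g+O(\log g),$$
and the same holds with `non-solvable' in place of `non-nilpotent'. By the congruence subgroup property \cite{Me,BMS}, a quotient as in (i) has a nilpotent normal subgroup modulo which it is a quotient of some $\Sp_{2g}(\Z/m)$. In particular, its non-abelian composition factors are groups $\PSp_{2g}(p)$ for distinct primes $p$.

\section{Preliminaries}

\subsection{General notation}
Throughout, $\F$ is an algebraically closed field of characteristic $p\geq0$, and modules are finite-dimensional.

Surfaces are compact, connected and oriented. We write $\Si_{h,b}$ for the surface of genus $h$ with $b$ boundary components, $\Mod(S)$ for the mapping class group of $S$ relative to $\partial S$, and $\hat S$ for the closed surface obtained by capping $\partial S$ with discs. Homology is integral unless stated otherwise. We put
$$\Si:=\Si_{g,1},\qquad \Ga=\Ga_g:=\Mod(\Si),\qquad H:=H_1(\Si).$$
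The map $\Ga\to\Mod(\hat\Si)$ is onto, and it maps $\I$ onto the Torelli group of $\hat\Si$. So it suffices to prove the main theorems for $\Si$, except for Theorem~\ref{TD}(ii), which we prove for $\hat\Si$.

A {\em curve} is an oriented simple closed curve, taken up to isotopy. Two curves are {\em dual} if they meet once, transversally. A {\em handle} is a subsurface homeomorphic to $\Si_{1,1}$. Signs are chosen so that $T_c$ acts on homology by $v\mapsto v+\langle c,v\rangle c$. We set
$$x_c:=T_c-1.$$
The change of coordinates principle \cite[\S1.3]{FM} will be used freely. A class in $H_1(S)$ is represented by a non-separating curve if and only if its image in $H_1(\hat S)$ is primitive, see \cite{MP}. These classes generate $H_1(S)$ if $S$ has positive genus.

An {\em $s$-system} is a sequence $\bc=(c_1,\dots,c_s)$ of disjoint curves in $\Si$ with connected complement. Cutting along $\bc$ gives a surface $\Si_\bc$ of genus $g-s$. The group $\Ga$ is transitive on $s$-systems, and the stabilizer $\Ga_\bc$ of $\bc$ is the image of $\Mod(\Si_\bc)$. We write $[c]$ for the class of $c$ in $H$, $\Z\bc$ for the span of the $[c_i]$, and $\bc^\perp$ for its orthogonal complement. The image of $H_1(\Si_\bc)$ in $H$ is $\bc^\perp$, and $H_1(\hat\Si_\bc)=\bc^\perp/\Z\bc$.

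\subsection{Generators}\label{SSGen}
Let $S=\Si_{h,b}$ with $h\geq2$ and $b\geq1$. Then $\Mod(S)$ is generated by the twists about $2h+b$ non-separating {\em Humphries curves}, see \cite[\S2]{LP} and \cite[\S4.4]{FM}. They are:
\begin{enumerate}
\item[$\bullet$] a chain $k_1,\dots,k_{2h}$, with $k_i$ dual to $k_{i+1}$;
\item[$\bullet$] a curve $k_0$ dual to $k_4$;
\item[$\bullet$] $b-1$ curves dual to $k_2$, obtained by moving $k_1$ successively across $b-1$ boundary components.
\end{enumerate}
All other pairs of these curves are disjoint. If $h\geq3$ then $\Mod(S)$ is perfect, see \cite[\S5.1]{FM}.

\begin{Lemma}\label{LGen}
Let $S=\Si_{h,b}$ with $h\geq4$ and $b\geq1$.
\begin{enumerate}
\item[{\rm (i)}] If $c_1,c_2$ are disjoint curves with connected complement, then their stabilizers generate $\Mod(S)$.
\item[{\rm (ii)}] Let $P\subset Q$ be subsurfaces homeomorphic to $\Si_{1,2}$ and $\Si_{2,2}$, both containing a given component of $\partial S$, and let $R$ be the closure of $S\setminus P$. Then $\Mod(Q)$ and $\Mod(R)$ generate $\Mod(S)$.
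\end{enumerate}
\end{Lemma}
\begin{proof}
(i) We may take $c_1=k_2$ and $c_2=k_6$. Each Humphries curve is disjoint from one of these.

(ii) Choose the Humphries curves so that the given component is not among the $b-1$ components above, and so that $R$ is filled by the curves other than $k_{2h-1},k_{2h}$. We may take $Q$ to be the complement of the subsurface filled by the curves other than $k_{2h-3},\dots,k_{2h}$. Then $k_{2h-1}$ and $k_{2h}$ lie in $Q$.
\end{proof}

The next lemma is well known, cf. \cite[\S2]{KP}.

\begin{Lemma}\label{LTriv}
Let $S=\Si_{h,b}$ with $h\geq3$ and $b\geq1$, and let $c,d$ be dual curves in $S$. A homomorphism from $\Mod(S)$ which maps $\langle T_c,T_d\rangle$ to a nilpotent group is trivial.
\end{Lemma}
\begin{proof}
By the braid relation, $T_c$ and $T_d$ are conjugate in $\langle T_c,T_d\rangle$. A nilpotent group with cyclic abelianization is cyclic, so $T_c$ and $T_d$ have the same image. The same then holds for every dual pair, so all the Humphries generators have the same image. Now use that $\Mod(S)$ is perfect.
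\end{proof}

\subsection{Homologous curves and the Torelli group}

\begin{Lemma}\label{LChain}
Let $S$ have genus $h\geq3$, and let $c,c'$ be non-separating curves in $S$ which are homologous in $\hat S$. Then $c$ and $c'$ are joined by a finite sequence of non-separating curves, all homologous in $\hat S$, in which any two consecutive curves are disjoint and either
\begin{enumerate}
\item[{\rm (1)}] bound a subsurface homeomorphic to $\Si_{1,2}$, or
\item[{\rm (2)}] bound a pair of pants together with a component of $\partial S$.
\end{enumerate}
If $\partial S$ is connected, then steps of type {\rm (1)} suffice.
\end{Lemma}
\begin{proof}
In a closed surface of genus at least $3$, two homologous non-separating curves are joined by a sequence of curves in the same class with consecutive terms disjoint, see \cite[Theorem 1.9]{P1}. Two such consecutive curves bound a subsurface $\Si_{k,2}$, which can be cut into $k$ copies of $\Si_{1,2}$. Each copy can be isotoped off the discs $\hat S\setminus S$. Two curves of $S$ which are isotopic in $\hat S$ are related by an isotopy crossing these discs one at a time, that is, by steps of type (2). Finally, if $\partial S$ is connected, the complement of the pair of pants in (2) is $\Si_{h-1,2}$, which can again be cut into copies of $\Si_{1,2}$.
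\end{proof}

We need the following theorem of Church and Putman \cite[\S4]{CP}, see also \cite[\S4]{CEP} and, for closed surfaces, \cite{P2}.

\begin{Theorem}\label{TCP}
Let $g\geq3$. There are disjoint handles $X_1,\dots,X_g$ in $\Si$ and subsurfaces $Y_J\cong\Si_{|J|,1}$, for $J\subseteq\{1,\dots,g\}$, with the following properties. The surface $Y_J$ contains $X_i$ for $i\in J$, is disjoint from $X_i$ for $i\notin J$, and is isotopic into $Y_{J'}$ if $J\subseteq J'$. The group $\I$ is generated by its elements supported in the $Y_J$ with $|J|=3$.
\end{Theorem}

We fix these handles, and dual curves $a_i,b_i\subset X_i$ with $\langle b_i,a_i\rangle=1$. The subgroups $B_i:=\langle T_{a_i},T_{b_i}\rangle$ commute with each other. We identify $\Ga_{g-1}$ with $\Mod(Y_{\{2,\dots,g\}})$.

\subsection{Additive functions}
Let $f$ be a function from the non-separating curves of $S$ to an abelian group. We call $f$ {\em additive} if
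\begin{equation}\label{EAdd}
f(T_ba)=f(a)+f(b)\quad\text{for all dual $a,b$ with $\langle b,a\rangle=1$}.
\end{equation}
The non-separating curves in a handle $X$ correspond to the primitive vectors of $H_1(X)$, and (\ref{EAdd}) says that $f(u+v)=f(u)+f(v)$ for every basis $\{u,v\}$ of $H_1(X)$. Applying this also to $\{u+v,-v\}$, we get $f(-v)=-f(v)$. Hence
\begin{equation}\label{EAdd2}
f(T_b^{\pm1}a)=f(a)\pm\langle b,a\rangle f(b)\quad\text{if $a,b$ are dual or disjoint}.
\end{equation}

Let $US$ be the unit tangent bundle of $S$, let $z\in H_1(US)$ be the class of the fibre, and let $\tilde c\in H_1(US)$ be the tangent lift of a curve $c$. If a subsurface $Y$ has oriented boundary components $\delta_i$, the Poincar\'e--Hopf theorem gives
\begin{equation}\label{EPH}
\sum_i\tilde\delta_i=\chi(Y)z.
\end{equation}
The following is a version of a theorem of Humphries and Johnson \cite{HJ}.

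\begin{Lemma}\label{LHJ}
Let $S=\Si_{h,b}$ with $h\geq2$ and $b\geq1$. The classes $\tilde c$ of non-separating curves generate $H_1(US)$. Every additive function on $S$ has the form $c\mapsto\lambda(\tilde c)$ for a unique homomorphism $\lambda$ on $H_1(US)$.
\end{Lemma}
\begin{proof}
The group $H_1(US)$ is an extension of $H_1(S)$ by $\Z z$, and it is free of rank $2h+b$. There is a pair of pants in $S$ with non-separating boundary curves, so the first claim follows from (\ref{EPH}).

Let $M$ be the abelian group generated by the non-separating curves subject to (\ref{EAdd}). The function $c\mapsto\tilde c$ is additive, since every non-separating curve in a handle has winding number zero for the framing coming from a flat torus. So $M$ maps onto $H_1(US)$. By (\ref{EAdd2}), the span of the Humphries curves in $M$ is stable under $\Mod(S)$. As $\Mod(S)$ is transitive on non-separating curves, this span is $M$. Thus $M$ is generated by $2h+b$ elements, and $M\to H_1(US)$ is an isomorphism.
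\end{proof}

\section{Rank and dimension}

\subsection{Rank and composition factors}
Since $\Ga$ is transitive on $s$-systems, a non-zero $\F\Ga$-module $V$ has $\rk(V)<s$ if and only if $x_{a_1}\cdots x_{a_s}V=0$.

\begin{Lemma}\label{LComp}
Let $0\leq s\leq g-2$. If $x_{a_1}\cdots x_{a_s}$ annihilates all composition factors of an $\F\Ga$-module $V$, then it annihilates $V$.
\end{Lemma}
\begin{proof}
We may assume that $s\geq1$. The augmentation ideal $\Delta_i$ of $\F B_i$ is generated by $x_{a_i}$ as a two-sided ideal. So $\Delta_1\cdots\Delta_s$ annihilates the composition factors, whence $\Delta_1^{m_1}\cdots\Delta_s^{m_s}V=0$ for some $m_1,\dots,m_s\geq1$. Fix $i\leq s$, and put $U:=\prod_{j\neq i}\Delta_j^{m_j}V$. This is a module for the mapping class group of the complement of the handles $X_j$ with $j\leq s$, $j\neq i$. That surface has genus $g-s+1\geq3$, and $B_i$ acts unipotently on $U$. By Lemma~\ref{LTriv}, $\Delta_iU=0$. So we can replace the exponents $m_i$ by $1$, one at a time.
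\end{proof}

\subsection{A dimension bound}
We now prove Theorem~\ref{TB}(i). Inductions on the genus using eigenspaces of a Dehn twist are standard in this subject, see \cite{FH,Ko,KP}.

\begin{Theorem}\label{TDim}
Let $0\leq s\leq g-2$, and let $V$ be an $\F\Ga_g$-module with $\dim V<2^s$. Then $x_{a_1}\cdots x_{a_s}V=0$.
\end{Theorem}
\begin{proof}
We use induction on $s$, for all $g$ at once. If $s=0$ then $V=0$. Let $s\geq1$, and take a composition series $(V_k)$ of $V$ for $\langle T_{a_1}\rangle\times\Ga_{g-1}$. On each factor, $T_{a_1}$ acts by a scalar and $\Ga_{g-1}$ acts irreducibly. If all the factors have dimension less than $2^{s-1}$, then $x_{a_2}\cdots x_{a_s}V=0$ by induction and Lemma~\ref{LComp} for $\Ga_{g-1}$.

Otherwise, let $\dim V_k/V_{k-1}\geq2^{s-1}$, and let $T_{a_1}$ act on this factor by $\mu$. Since $T_{a_1}-\mu$ maps $V_k$ into $V_{k-1}$, its kernel has dimension at least $2^{s-1}$. So the $\F\Ga_{g-1}$-module $(T_{a_1}-\mu)V$ has dimension less than $2^{s-1}$, and by induction it is annihilated by $x_{a_2}\cdots x_{a_s}$. In other words, $T_{a_1}$ acts by the scalar $\mu$ on $U:=x_{a_2}\cdots x_{a_s}V$. Now $U$ is a module for the mapping class group of the complement of $X_2,\dots,X_s$, which has genus at least $3$. By Lemma~\ref{LTriv}, $x_{a_1}U=0$.
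\end{proof}

\subsection{Projective representations}

\begin{Lemma}\label{LLift}
Let $g\geq3$. Every projective representation $\rho:\Ga_g\to\operatorname{PGL}(V)$ with $0<\dim V<2^{g-2}$ lifts to a linear representation.
\end{Lemma}
\begin{proof}
We use induction on $g$. If $g=3$ then $\dim V=1$. Let $g\geq4$. As $\Ga_g$ is perfect, the obstruction to lifting $\rho$ lies in
$$H^2(\Ga_g,\F^\times)=\operatorname{Hom}(H_2(\Ga_g),\F^\times).$$
By Harer stability, $H_k(\Ga_h)\to H_k(\Ga_{h+1})$ is onto for $k\leq 2h/3$, see \cite{W}. So it suffices to show that the obstruction vanishes on $\Ga_{g-1}$.

Let $t\in\operatorname{GL}(V)$ lift $\rho(T_{a_1})$. If $t$ is a scalar then $\rho$ is trivial. Otherwise let $W$ be an eigenspace of $t$. Taking commutators with $t$ defines a homomorphism $\Ga_{g-1}\to\F^\times$, which is trivial since $\Ga_{g-1}$ is perfect. So $W$ is invariant under $\rho(\Ga_{g-1})$. The projective representations $W$, $V/W$ and $V$ of $\Ga_{g-1}$ have the same obstruction, and one of the first two has dimension less than $2^{g-3}$. Now apply the inductive hypothesis.
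\end{proof}

\section{Modules of rank at most $g-2$}

In this section we prove Theorem~\ref{TA}, in the following form:

\begin{Theorem}\label{TSmall}
Let $g\geq3$, and let $V$ be an irreducible $\F\Ga$-module with $\rk(V)\leq g-2$. Then $\I$ acts trivially on $V$. If $p>0$, then $V$ is inflated from $\Sp_{2g}(p)$.
\end{Theorem}

\subsection{Symbols}
Let $V$ be an $\F\Ga$-module. A {\em symbol of degree $s$} is a $\Ga$-equivariant function $f$ from $s$-systems to $V$ which is additive in each variable. This means that fixing all curves but one, say as an $(s-1)$-system $\bc$, leaves an additive function on $\Si_\bc$. A symbol of degree $0$ is just a vector fixed by $\Ga$. Permuting the variables of a symbol gives a symbol.

\begin{Proposition}\label{PSymbol}
If $V\neq0$ and $r:=\rk(V)\leq g-2$, then there is a non-zero symbol of degree $r$.
\end{Proposition}
\begin{proof}
If $r=0$ then $\Ga$ acts trivially. Let $r\geq1$ and $\ba:=(a_1,\dots,a_r)$. By the definition of rank, the space $x_{a_1}\cdots x_{a_r}V$ is fixed pointwise by the twist about every non-separating curve in $\Si_\ba$. As $g-r\geq2$, it is fixed pointwise by $\Ga_\ba$, and in particular by every $T_{a_i}$ with $i\leq r$.

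Fix $i\leq r$, and consider the operators $x:=x_{a_i}$ and $y:=x_{b_i}$ on the $\F B_i$-module $U_i:=\prod_{j\leq r,\,j\neq i}x_{a_j}V$. We have just seen that $x^2=0$, and so $y^2=0$ by conjugacy. The braid relation becomes
\begin{equation}\label{EBraid}
x+xyx=y+yxy.
\end{equation}

Put $\theta_i:=x_{a_i}x_{b_i}x_{a_i}$. We claim that $\theta_1\cdots\theta_rV\neq0$. If not, there is an $i$ such that
$$U:=\theta_1\cdots\theta_{i-1}x_{a_{i+1}}\cdots x_{a_r}V\subseteq U_i$$
satisfies $xU\neq0$ and $xyxU=0$. Conjugating by $T_{a_i}T_{b_i}T_{a_i}$ gives $yxyU=0$, so $x=y$ on $U$ by (\ref{EBraid}). But $U$ is a module for the mapping class group of the complement of the $X_j$ with $j\leq r$, $j\neq i$, which has genus at least $3$. So $xU=0$ by Lemma~\ref{LTriv}, a contradiction.

Choose $0\neq w\in\theta_1\cdots\theta_rV$. As $\Ga_\ba$ fixes $w$, the formula $f(\varphi\ba):=\varphi w$ for $\varphi\in\Ga$ defines a non-zero equivariant function on $r$-systems. Multiplying (\ref{EBraid}) by $xy$ on the left gives $xyx+xyxyx=0$ on $U_i$. Since $w\in xyxU_i$, we get $xw=0$ and $xyw=-w$. Therefore $T_{a_i}T_{b_i}w=yw$, that is,
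$$T_{b_i}w=w+T_{a_i}T_{b_i}w.$$
As $T_{a_i}T_{b_i}a_i=b_i$, this is the relation (\ref{EAdd}) in the $i$th variable for the system $\ba$ and the curve $b_i$. All instances of that relation are equivalent under $\Ga$, so $f$ is a symbol.
\end{proof}

In \S\ref{SSTwo} and \S\ref{SSThree} we make the following assumption:
\begin{equation}\label{EMin}
\text{$1\leq s\leq g-2$, and all symbols of degree less than $s$ vanish.}
\end{equation}
We let $f$ be any symbol of degree $s$. Statements about its first variables then apply to any others as well.

\subsection{One and two variables}\label{SSTwo}
For a system $\bc$, let $\zeta_j\in H_1(U\Si_\bc)$ be the sum of the tangent lifts of the two boundary components of $\Si_\bc$ which come from $c_j$, taken with the boundary orientation. Then
\begin{equation}\label{EKer}
\text{the kernel of $H_1(U\Si_\bc)\to\bc^\perp$ is generated by $z$ and the $\zeta_j$.}
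\end{equation}

\begin{Lemma}\label{LOne}
Let $\bc$ be an $(s-1)$-system. Then $f(d,\bc)$ is the value at $[d]$ of a homomorphism $\bc^\perp\to V$.
\end{Lemma}
\begin{proof}
By Lemma~\ref{LHJ}, $f(d,\bc)=\lambda_\bc(\tilde d)$ for a unique homomorphism $\lambda_\bc:H_1(U\Si_\bc)\to V$. Let $\xi$ stand for $z$ or for one of the $\zeta_j$, and put $f_\xi(\bc):=\lambda_\bc(\xi)$. By uniqueness, $f_\xi$ is equivariant. In view of (\ref{EMin}) and (\ref{EKer}), it suffices to show that $f_\xi$ is additive in each variable $c_k$.

Cut $\Si$ along the curves $c_j$ with $j\neq k$. Let $X$ be a handle in the resulting surface, and let $Y$ be the complement of $X$, which has genus $g-s+1\geq2$. Let $c_k$ range over the non-separating curves in $X$. Then $\xi$ is the image of a class in $H_1(UY)$ which does not depend on $c_k$. This is clear unless $\xi=\zeta_k$. In that case, cutting $X$ along $c_k$ gives a pair of pants, so $\zeta_k=-z-\widetilde{\partial X}$ by (\ref{EPH}).

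By Lemma~\ref{LHJ}, we can write this class as $\sum_in_i\tilde d_i$ with $d_i$ non-separating in $Y$. Then $f_\xi(\bc)=\sum_in_if(d_i,\bc)$ for all $c_k$ in $X$, and the right-hand side satisfies (\ref{EAdd}) in $c_k$.
\end{proof}

We write $f(u,\bc)$ for the value of this homomorphism at $u\in\bc^\perp$, and similarly for the other variables.

\begin{Lemma}\label{LTwo}
Let $s\geq2$, and let $\be$ be an $(s-2)$-system.
\begin{enumerate}
\item[{\rm (i)}] There is a bilinear map $\Phi:\Z\be\times\be^\perp\to V$ such that $\Phi(m,[d])=f(m,d,\be)$ for all $m\in\Z\be$ and all non-separating $d$ in $\Si_\be$.
\item[{\rm (ii)}] For fixed $\be$, the vector $f(c,d,\be)$ depends only on $[c]$ and $[d]$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) It suffices to treat $m=[e_l]$. For any handle $X$ in $\Si_\be$, the class $m$ is a combination of classes of non-separating curves in the complement of $X$. Hence $d\mapsto f(m,d,\be)$ is additive, and it has the form $d\mapsto\lambda(\tilde d)$ by Lemma~\ref{LHJ}. We must show that $\lambda(\xi)=0$ when $\xi$ is $z$ or some $\zeta_j$.

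Cut $\Si_\be$ along a separating curve into $Y_1\cong\Si_{1,3}$, containing the two boundary components which come from $e_l$, and a surface $Y_2$ of genus $g-s+1\geq2$. The class $\xi$ comes from $H_1(UY_2)$; for $\xi=\zeta_l$ this is (\ref{EPH}) applied to $Y_1$. So $\xi=\sum_in_i\tilde d_i$ with $d_i$ non-separating in $Y_2$, and $\sum_in_i[d_i]=0$. Also, $m=\sum_jm_j[c_j]$ with $c_j$ non-separating in $Y_1$. Therefore
$$\lambda(\xi)=\sum_jm_j\sum_in_if(c_j,d_i,\be)=0,$$
by Lemma~\ref{LOne} applied to the second variable.

(ii) Let $c,c'$ be non-separating curves in $\Si_\be$ with $[c']-[c]\in\Z\be$. We claim that
\begin{equation}\label{EDiff}
f(c',v,\be)-f(c,v,\be)=\Phi([c']-[c],v)\quad\text{for all $v\in(c,\be)^\perp$}.
\end{equation}
The case $[c']=[c]$ gives (ii). Both sides of (\ref{EDiff}) add up along a sequence of curves, so we may assume that $c,c'$ are consecutive curves as in Lemma~\ref{LChain}. Then $c\cup c'$ cuts $\Si_\be$ into two pieces, whose homology groups together map onto $(c,\be)^\perp$. Either both pieces have positive genus, or one is a pair of pants. In the latter case the other piece has positive genus, and it has boundary curves $c,c'$, whose classes generate the homology of the pair of pants.

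In both cases, $(c,\be)^\perp$ is generated by classes of curves $d$ which are non-separating in one of the pieces. For such $d$, both $(c,d,\be)$ and $(c',d,\be)$ are systems. So (\ref{EDiff}) for $v=[d]$ follows from (i) and Lemma~\ref{LOne} applied to the first variable.
\end{proof}

\subsection{Three variables}\label{SSThree}
Throughout the subsection $s\geq3$, and $\be$ is an $(s-3)$-system. The surface $S:=\Si_\be$ has genus $h=g-s+3\geq5$.

Let $d$ be a non-separating curve in $S$, and put $K:=\Z[d]+\Z\be$. We call a pair $(u,v)$ of elements of $K^\perp$ {\em admissible} if $\langle u,v\rangle=0$ and the images of $u,v$ are part of a basis of $K^\perp/K$. Equivalently, $u=[c_2]$ and $v=[c_3]$ for some system $(d,c_2,c_3,\be)$. By Lemma~\ref{LTwo}(ii), the vector
$$f_d(u,v):=f(d,c_2,c_3,\be)$$
is well defined. By Lemma~\ref{LOne}, for fixed $v$ it extends to a homomorphism in $u\in K^\perp\cap v^\perp$, and similarly for fixed $u$. Applying Lemma~\ref{LTwo}(ii) to the first and third variables, we get:
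\begin{equation}\label{EVan}
\begin{gathered}
\text{if $[d']=[d]$ and $(d,c,\be)$, $(d',c,\be)$ are systems,}\\
\text{then $f_{d'}([c],v)=f_d([c],v)$ whenever $([c],v)$ is admissible.}
\end{gathered}
\end{equation}
The same holds with the two arguments interchanged.

A {\em block from $d$ to $d'$} is a subsurface $P\cong\Si_{1,2}$ of $S$ with oriented boundary $d'-d$. The closure $R$ of its complement is connected of genus $h-2\geq3$. Let $A$ be the homology of a handle in $P$, and let $B$ be the homology of a subsurface $\Si_{h-2,1}$ of $R$. Then we have an orthogonal decomposition
$$K^\perp=K\oplus A\oplus B,$$
and $H_1(R)$ has image $K\oplus B$. We write $u_A,u_B$ for the components of $u\in K^\perp$, and put
$$\omega_P(u,v):=\langle u_A,v_A\rangle.$$
This form depends only on $P$, since $K\oplus A$ does.

\begin{Lemma}\label{LBlock}
For each block $P$ from $d$ to $d'$ there is a unique $\gamma(P)\in V$ such that
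$$f_{d'}(u,v)-f_d(u,v)=\omega_P(u,v)\,\gamma(P)\quad\text{for all admissible $(u,v)$}.$$
\end{Lemma}
\begin{proof}
Denote the left-hand side by $D(u,v)$. We write $\epsilon_i,\eta_i$ for a symplectic basis of $B$, with $\langle\epsilon_i,\eta_i\rangle=1$. Given two vectors of $B$, we can choose this basis so that $\epsilon_3,\eta_3$ are orthogonal to both.

{\em Step 1: for fixed $v$, the vector $D(u,v)$ depends only on $u_A$.} Take $\epsilon_3,\eta_3$ orthogonal to $v$. The group $(K\oplus B)\cap v^\perp$ is generated by $\eta_3$ and the elements $\epsilon_3+w$, where $w\in K\oplus B$ is orthogonal to $v,\epsilon_3,\eta_3$. Each of these generators forms an admissible pair with $v$ and is the class of a non-separating curve in $R$. So the homomorphism $D(\,\cdot\,,v)$ vanishes on $(K\oplus B)\cap v^\perp$ by (\ref{EVan}). By symmetry, for fixed $u$, the vector $D(u,v)$ depends only on $v_A$.

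{\em Step 2: $D(u,v)=D_0(u_A,v_A)$ for a bilinear map $D_0:A\times A\to V$.} If $v_B$ is primitive, then $K^\perp\cap v^\perp$ projects onto $A$. So by Step 1, $D(u,v)=\psi_v(u_A)$ for a unique homomorphism $\psi_v:A\to V$.

Suppose that $v_A=v'_A$, and that $v_B=\epsilon_1$, $v'_B=\epsilon_2$ for some symplectic basis. Given $\alpha\in A$, put
$$u:=\alpha+\langle\alpha,v_A\rangle(\eta_1+\eta_2)+\epsilon_3.$$
Both $(u,v)$ and $(u,v')$ are admissible, and $D(u,v)=D(u,v')$ by Step 1. So $\psi_v=\psi_{v'}$. Now let $v_A=v'_A$, with $v_B,v'_B$ any primitive vectors. Choosing $\epsilon_3,\eta_3$ orthogonal to both, we can compare each of $v,v'$ in this way with $v_A+\epsilon_3$. Hence $\psi_v$ depends only on $v_A$, and we set $D_0(\alpha,v_A):=\psi_v(\alpha)$.

For an arbitrary admissible pair $(u,v)$, take $\epsilon_3,\eta_3$ orthogonal to $u$ and $v$. Then $(u,v+\epsilon_3)$ is admissible, and
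$$D(u,v)=D(u,v+\epsilon_3)=D_0(u_A,v_A).$$
The map $D_0$ is additive in its first argument. Every element of $A\times A$ comes from an admissible pair, so $D_0$ is determined by $D$. By symmetry, it is additive in its second argument too.

{\em Step 3: $D_0$ is alternating.} A primitive $\alpha\in A$ is the class of a non-separating curve in $P$, and $(\alpha,\alpha+\epsilon_1)$ is admissible. So $D_0(\alpha,\alpha)=0$ by (\ref{EVan}). Apply this to $\alpha_1$, $\alpha_2$ and $\alpha_1+\alpha_2$, where $\alpha_1,\alpha_2$ is a symplectic basis of $A$. We conclude that the lemma holds precisely for $\gamma(P)=D_0(\alpha_1,\alpha_2)$.
\end{proof}

\begin{Lemma}\label{LThree}
Let $Y\cong\Si_{3,1}$ be a subsurface of $S$. If $\bc,\bc'$ are $3$-systems in $Y$ with $[c_i]=[c_i']$ for $i=1,2,3$, then $f(\bc,\be)=f(\bc',\be)$.
\end{Lemma}
\begin{proof}
By uniqueness in Lemma~\ref{LBlock}, $\gamma(\varphi P)=\varphi\gamma(P)$ for all $\varphi\in\Ga_\be$.

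{\em Step 1: adjacent blocks.} Let $P$ be a block from $d$ to $d'$, with complement $R$. Choose a block $P'\subset R$ from $d'$ to some $d''$, so that $Q:=P\cup P'\cong\Si_{2,2}$. Then
\begin{equation}\label{EQ}
f_{d''}(u,v)-f_d(u,v)=\omega_P(u,v)\gamma(P)+\omega_{P'}(u,v)\gamma(P').
\end{equation}
Let $\alpha_1,\alpha_2$ and $\alpha_1',\alpha_2'$ be symplectic bases of handles in $P$ and $P'$. The pair $u=\alpha_1+\alpha_1'$, $v=\alpha_2-\alpha_2'$ is admissible, and $u$ is the class of a non-separating curve in $Q$. For this pair the left-hand side of (\ref{EQ}) vanishes by (\ref{EVan}). Hence $\gamma(P)=\gamma(P')$.

{\em Step 2: $\gamma(P)$ depends only on $d$.} The group $\Mod(R)$ fixes $P$, and so it fixes $\gamma(P)$. The group $\Mod(Q)$ fixes $d$, $d''$ and the form $\omega_P+\omega_{P'}$, which takes the value $1$ on some admissible pair. By (\ref{EQ}) and Step 1, it also fixes $\gamma(P)$. By Lemma~\ref{LGen}(ii), $\gamma(P)$ is fixed by $\Ga_{(d,\be)}$. This group is transitive on the blocks starting at $d$, so we may write $\gamma(P)=\gamma_1(d)$. The function $\gamma_1$ is $\Ga_\be$-equivariant, and by Step 1 it takes the same value at the two ends of any block.

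Let $\bc,\bc'$ be as in the statement. By Lemma~\ref{LChain} for $Y$, the curves $c_1$ and $c_1'$ are joined by a sequence of blocks, each traversed in one direction or the other. Hence
\begin{equation}\label{EG1}
f(\bc',\be)-f(\bc,\be)\in\Z\gamma_1(c_1).
\end{equation}
Interchanging the first two variables of $f$, we get a $\Ga_\be$-equivariant function $\gamma_2$ such that
\begin{equation}\label{EG2}
f(\bc',\be)-f(\bc,\be)\in\Z\gamma_2(c_2).
\end{equation}

{\em Step 3: $\gamma_1$ is constant.} Take a block $P\subset Y$ from a non-separating curve $c_1$ of $Y$ to a curve $c_1'$. Let $\alpha_1,\alpha_2$ and $\epsilon,\eta$ be symplectic bases of handles in $P$ and in $Y\setminus P$. Put $u:=\alpha_1+\epsilon$ and $v:=\alpha_2-\eta$, so that $\omega_P(u,v)=1$. Complete $c_1$ and $c_1'$ to $3$-systems $\bc,\bc'$ in $Y$ whose second and third classes are $u$ and $v$. Then
\begin{equation}\label{EG3}
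\gamma_1(c_1)=f(\bc',\be)-f(\bc,\be).
\end{equation}
This vector is fixed by $\Ga_{(c_1,\be)}$, and by (\ref{EG2}) it is also fixed by $\Ga_{(c_2,\be)}$. By Lemma~\ref{LGen}(i), it is fixed by $\Ga_\be$. Since $\Ga_\be$ is transitive on the non-separating curves of $S$, the function $\gamma_1$ is constant. Denote its value by $\gamma(\be)$.

{\em Step 4: $\gamma(\be)=0$.} The function $\be\mapsto\gamma(\be)$ is $\Ga$-equivariant by construction. Fix the curves $e_j$ with $j\neq k$, and let $e_k$ range over a handle $X$ disjoint from them. Choose $Y\cong\Si_{3,1}$ disjoint from $X$ and from these $e_j$. Then (\ref{EG3}) computes $\gamma(\be)$ with the same $\bc,\bc'$ for all $e_k$ in $X$, so $\gamma(\be)$ satisfies (\ref{EAdd}) in $e_k$. Thus $\gamma$ is a symbol of degree $s-3$, and it vanishes by (\ref{EMin}). The lemma now follows from (\ref{EG1}).
\end{proof}

\subsection{Proof of Theorem~\ref{TSmall}}
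By Proposition~\ref{PSymbol}, there is a non-zero symbol of degree at most $g-2$. Let $f$ be one of least degree $s$. If $s=0$ then $V$ is trivial, so assume (\ref{EMin}). The vector $w:=f(a_1,\dots,a_s)$ is non-zero, by equivariance.

Let $\tau\in\I$ be supported in $Y_J$ with $|J|=3$. Then $\tau$ fixes $a_i$ for $i\notin J$, and it maps each $a_i$ with $i\in J$ to a homologous curve in $Y_J$. So $\tau w=w$: this is clear if $J\cap\{1,\dots,s\}$ is empty, and it follows from Lemma~\ref{LOne}, \ref{LTwo}(ii) or \ref{LThree} if this set has one, two or three elements, respectively. By Theorem~\ref{TCP}, $\I$ fixes $w$. Since $\I$ is normal and $V$ is irreducible, $\I$ acts trivially on $V$.

Next we show that $T_{a_1}$ is unipotent on $V$. Let $W\neq0$ be its eigenspace for an eigenvalue $\mu\neq1$. Then $W=x_{a_1}W$, and $W$ is stable under the stabilizer of $a_1$. Take $k\geq1$ maximal with $W':=x_{a_1}\cdots x_{a_k}W\neq0$. Then $k\leq\rk(V)\leq g-2$. By maximality, the twists about the non-separating curves of $\Si_{(a_1,\dots,a_k)}$ fix $W'$ pointwise. They generate $\Ga_{(a_1,\dots,a_k)}$, which contains $T_{a_1}$. This contradicts $\mu\neq1$.

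Finally, let $p>0$. Then $T_{a_1}^q$ acts trivially for some power $q$ of $p$. By Mennicke's theorem \cite{Me,BMS}, the normal closure in $\Sp_{2g}(\Z)$ of the image of $T_{a_1}^q$ is the principal congruence subgroup of level $q$. So $V$ is an irreducible module for $\Sp_{2g}(\Z/q)$. The kernel of $\Sp_{2g}(\Z/q)\to\Sp_{2g}(p)$ is a normal $p$-subgroup, and so it acts trivially. \qed

\medskip
Combining Lemma~\ref{LLift}, Theorem~\ref{TDim} with $s=g-2$, and Theorem~\ref{TSmall}, we obtain Theorem~\ref{TB}(ii):

\begin{Theorem}\label{TClass}
Let $g\geq3$ and $p>0$. Every irreducible projective representation of $\Ga$ over $\F$ of dimension less than $2^{g-2}$ is afforded by an irreducible $\F\Sp_{2g}(p)$-module. In particular, it is trivial on $\I$.
\end{Theorem}

\section{Finite quotients of mapping class groups}

We use two known bounds, valid for $g\geq3$. By \cite{BGP},
\begin{equation}\label{EIndex}
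\text{proper subgroups of $\Ga$ have index at least $2^{g-1}(2^g-1)\geq4^{g-1}$.}
\end{equation}
By \cite[Theorem 3.18]{KP},
\begin{equation}\label{EOrder}
\text{non-trivial quotients of $\Ga$ have order at least $|\Sp_{2g}(2)|\geq2^{2g^2}$.}
\end{equation}
For the orders and the natural modules of the finite simple groups, see \cite[Chapter 5]{KL}.

\subsection{Simple quotients}
The following result implies Theorem~\ref{TC}.

\begin{Theorem}\label{TSimple}
Let $g\geq10$, and let $\pi:\Ga\to G$ be a surjection onto a finite simple group. If $\pi(\I)=1$, then $G\cong\PSp_{2g}(p)$ for a prime $p$. Otherwise, $G$ is alternating of degree at least $2^{g-1}(2^g-1)$, or classical of dimension at least $2^{g-2}$, and in both cases $|G|\geq2^{4^{g-3}}$.
\end{Theorem}
\begin{proof}
The group $G$ is non-abelian, as $\Ga$ is perfect. If $\pi(\I)=1$, then by the congruence subgroup property $G$ is a quotient of some $\Sp_{2g}(\Z/m)$, and so $G\cong\PSp_{2g}(p)$.

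Let $\pi(\I)\neq1$, so that $\pi(\I)=G$. By (\ref{EOrder}), $|G|\geq2^{200}$. This excludes the sporadic groups and the Tits group, whose orders are less than $2^{180}$. If $G$ is alternating, the claims follow from (\ref{EIndex}).

Let $G$ be of Lie type. Then $G$ has a faithful irreducible projective representation in its defining characteristic, whose dimension $n$ is at most $248$ if $G$ is exceptional, and is that of the natural module if $G$ is classical. Its composition with $\pi$ is non-trivial on $\I$. By Theorem~\ref{TClass}, $n\geq2^{g-2}\geq256$. So $G$ is classical, and the order formulas give $|G|\geq2^{n^2/4}\geq2^{4^{g-3}}$.
\end{proof}

\subsection{Arbitrary quotients}

\begin{Theorem}\label{TLower}
Let $g\geq13$, and let $G$ be a finite quotient of $\Ga$ in which the image $N$ of $\I$ is not nilpotent. Then $|G|\geq2^{4^{g-3}}$.
\end{Theorem}
\begin{proof}
We may assume that $N$ has nilpotent image in every proper quotient of $G$. Then $G$ has a unique minimal normal subgroup $M$, since otherwise $N$ would embed in a product of two nilpotent groups. Moreover, $M\leq N$ and $N/M$ is nilpotent.

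{\em Case 1: $M$ is non-abelian.} Then $M$ is a product of $k$ simple groups, permuted transitively by $\Ga$. If $k>1$, then $k\geq4^{g-1}$ by (\ref{EIndex}), and $|G|\geq2^k$. If $k=1$, then $G$ is almost simple. As $G$ is perfect and $\operatorname{Out}(M)$ is solvable, $G=M$, and Theorem~\ref{TSimple} applies.

{\em Case 2: $M$ is an elementary abelian $p$-group.} We show that $\dim_{\F_p}M\geq4^{g-1}$. Suppose not.

If $M$ were contained in the Frattini subgroup of $G$, then nilpotency of $N/M$ would imply that of $N$, by Gasch\"utz's theorem \cite[III.3.5]{Hu}. So $G=ML$ for a maximal subgroup $L$ not containing $M$. The subgroup $C_L(M)$ is normal in $G$ and does not contain $M$, so it is trivial. Thus $G=M\rtimes L$ acts transitively by affine transformations on the vector space $M$, and its linear part $L\cong G/M$ is faithful and irreducible. The image $\bar N$ of $N$ in $L$ is nilpotent, and it is non-trivial since $N\neq M$.

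Let $\mathbb E$ be the finite field $\operatorname{End}_L(M)$. Then $\bar M:=M\otimes_{\mathbb E}\bar{\mathbb E}$ is an irreducible $L$-module of dimension less than $4^{g-1}$. If $A$ is an abelian normal subgroup of $L$, then by Clifford's theorem $\bar M$ is the sum of the eigenspaces of $A$, and $\Ga$ permutes them transitively. By (\ref{EIndex}) there is only one, so $A$ acts by scalars.

If $\bar N$ had class $c\geq3$, the $(c-1)$th term of its lower central series would be abelian, normal in $L$, and non-central. So $\bar N$ has class at most $2$, and $[\bar N,\bar N]$ acts by scalars. If $\bar N$ is abelian, then one of the generators of $\I$ from Theorem~\ref{TCP} acts on $\bar M$ by a scalar $\neq1$. Otherwise the commutator of two of these generators does so. In either case there is an element $\tau\in\Ga$, supported in a subsurface $\Si_{6,1}$, which acts on $\bar M$ by a scalar $\neq1$. Every conjugate of $\tau$ therefore has exactly one fixed point in the affine space $M$.

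Let $Z_1$ and $Z_2$ be regular neighborhoods of the chains $k_1,\dots,k_{12}$ and $k_{15},\dots,k_{26}$ from \S\ref{SSGen}. These are disjoint copies of $\Si_{6,1}$, so they support commuting conjugates $\tau_1,\tau_2$ of $\tau$. Hence $\tau_1$ and $\tau_2$ have the same fixed point. Every Humphries curve is disjoint from $Z_1$ or from $Z_2$, so its twist commutes with $\tau_1$ or with $\tau_2$, and thus fixes this point. Therefore $\Ga$ has a fixed point on $M$, contrary to transitivity.
\end{proof}

\subsection{Quotients from double covers}
It remains to prove Theorem~\ref{TD}(ii). We use the Prym representations of double covers, cf. \cite{Lo}, reduced modulo $3$.

\begin{Theorem}\label{TUpper}
Let $g\geq3$. The group $\Mod(\hat\Si)$ has a quotient of order at most $2^{g^24^{g+1}}$ in which the image of the Torelli group maps onto $\PSp_{2g-2}(3)$.
\end{Theorem}
\begin{proof}
Each non-zero $\kappa\in H^1(\hat\Si;\F_2)$ defines a connected double cover $S_\kappa\to\hat\Si$. Let $W_\kappa$ be the $(-1)$-eigenspace of the deck involution on $H_1(S_\kappa;\F_3)$. It is a symplectic space of dimension $2g-2$. A mapping class $\varphi$ lifts to a map $S_\kappa\to S_{\varphi\kappa}$, uniquely up to the deck involution. So $\Mod(\hat\Si)$ acts on the finite set $\bigsqcup_\kappa W_\kappa/\{\pm1\}$. The resulting permutation group has order at most
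$$|\Sp_{2g}(2)|\cdot|\PSp_{2g-2}(3)|^{4^g-1}\leq\big(2^{4g^2}\big)^{4^g}=2^{g^24^{g+1}}.$$

Fix $\kappa$. Its stabilizer contains the Torelli group and maps to $\PSp(W_\kappa)$. This map is onto. Indeed, $\kappa$ vanishes on some subsurface $Y\cong\Si_{g-1,1}$, and taking the difference of the two lifts of a class identifies $H_1(Y;\F_3)$ with $W_\kappa$, compatibly with the action of $\Mod(Y)$. Since $\PSp_{2g-2}(3)$ is simple, it now suffices to show that the Torelli group has non-trivial image in $\PSp(W_\kappa)$.

Choose a separating curve $\delta$ such that $\kappa$ is non-zero on both of its sides. Both sides have connected preimage. So $\delta$ lifts to two non-separating curves $\delta_1,\delta_2$ with opposite homology classes, and these classes are non-zero elements of $W_\kappa$. The element $T_\delta$ of the Torelli group lifts to $T_{\delta_1}T_{\delta_2}$, which acts on $W_\kappa$ by $v\mapsto v+2\langle\delta_1,v\rangle\delta_1$. This is a non-trivial transvection, so it is different from $\pm1$.
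\end{proof}

\end{document}
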